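\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Diff}{\mathrm{Diff}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Stable ergodicity depends on the topology]{Stable ergodicity depends on the topology and does not imply smooth robust transitivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every integer $k\ge2$ we construct a smooth partially hyperbolic symplectic diffeomorphism $f$ of $\T^4$ such that each diffeomorphism $C^k$-close to $f$ has an accessibility class of full volume. It has the following properties:
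\begin{enumerate}
\item $f$ is $C^s$-stably ergodic if and only if $s\ge k$;
\item $f$ is a $C^\infty$ limit of diffeomorphisms with a proper hyperbolic attractor;
\item the correlations of some smooth function decay no faster than $n^{-2/(k-1)}$.
\end{enumerate}
Hence the notions of $C^r$-stable ergodicity, $r=1,2,3,\dots$, are pairwise distinct. In particular the $C^2$ definition of Grayson, Pugh and Shub is strictly weaker than the $C^1$ definition now in common use. Moreover, for $r\ge2$, $C^r$-stable ergodicity does not imply robust transitivity, even in the $C^\infty$ topology.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Stable ergodicity means that a volume preserving diffeomorphism and all its volume preserving neighbors are ergodic. This requires a choice of topology. For $1\le s\le\infty$, we call a $C^\infty$ volume preserving diffeomorphism $f$ \emph{$C^s$-stably ergodic} if every volume preserving diffeomorphism of class $C^{\max(s,2)}$ in some $C^s$-neighborhood of $f$ is ergodic. The condition can only weaken as $s$ increases.

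Volume preserving Anosov diffeomorphisms are $C^1$-stably ergodic \cite{An}. The first non-Anosov example, the time-one map of the geodesic flow of a hyperbolic surface, is due to Grayson, Pugh and Shub \cite{GPS}, who worked in the $C^2$ topology. The theory initiated by Pugh and Shub \cite{PS} and developed by Burns and Wilkinson \cite{BW2} derives ergodicity from center bunching and accessibility. Center bunching is $C^1$-open. So is accessibility, when the center has dimension one \cite{Di} or two \cite{AV}. Thus the example of \cite{GPS} is in fact $C^1$-stably ergodic, and much of the later work uses this stronger notion \cite{DW,ACW}.

The notable exception is the theorem of F.~Rodriguez Hertz \cite{RH} on certain ergodic toral automorphisms (see also \cite{AU}). These are not accessible, and the proof uses KAM theory and a $C^5$ or finer topology. The proof does not tell whether the extra derivatives are needed.

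\begin{question}\label{q1}
Does stable ergodicity depend on the topology? In particular, is every $C^2$-stably ergodic diffeomorphism $C^1$-stably ergodic?
\end{question}

We know of no earlier example separating two of these notions.

The topological counterpart of stable ergodicity is \emph{$C^s$-robust transitivity}: every diffeomorphism in a $C^s$-neighborhood, conservative or not, has a dense orbit. The two theories share many examples and tools, such as the blenders of Bonatti and D\'iaz \cite{BD}, and their relation is a recurring problem; see the survey \cite{RHRHU}. Crovisier and Potrie \cite{CP} recently proved robust transitivity for a $C^1$-open and dense set of conservative partially hyperbolic diffeomorphisms with one-dimensional center. In the other direction, Shi \cite{Shi} showed that the partially hyperbolic automorphisms of Heisenberg nilmanifolds, which are stably ergodic, are not $C^1$-robustly transitive. His perturbations are small only in the $C^1$ topology, which leaves the smooth version of the problem.

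\begin{question}\label{q2}
Let $r\ge2$. Is every $C^r$-stably ergodic diffeomorphism $C^r$-robustly transitive? Is it at least $C^\infty$-robustly transitive?
\end{question}

We answer both questions with one family of examples.

\begin{thm}\label{thm A}
For every integer $k\ge2$ there is a $C^\infty$ partially hyperbolic diffeomorphism $f$ of $\T^4$, preserving a constant symplectic form, with the following properties.
\begin{enumerate}
\item Every volume preserving $C^k$ diffeomorphism sufficiently $C^k$-close to $f$ is ergodic, and has the Kolmogorov property.
\item There is a sequence of $C^\infty$ symplectic diffeomorphisms, neither ergodic nor transitive, which converges to $f$ in $C^s$ for every real $s<k$.
\item There is a sequence of diffeomorphisms, each with a proper hyperbolic attractor, which converges to $f$ in $C^\infty$.
\end{enumerate}
\end{thm}

\begin{cor}
For every integer $r\ge1$ there is a $C^{r+1}$-stably ergodic diffeomorphism which is neither $C^r$-stably ergodic nor $C^\infty$-robustly transitive.
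\end{cor}

\begin{proof}
Take $k=r+1$. A proper attractor gives a wandering open set, which excludes a dense orbit.
\end{proof}

Our examples are not accessible. We do not decide whether accessibility, or $C^1$-stable ergodicity, forces a conservative diffeomorphism to be $C^\infty$-robustly transitive.

\subsection{Main results}

A diffeomorphism $g$ of a closed manifold is \emph{partially hyperbolic} if it has a dominated invariant splitting $E^s\oplus E^c\oplus E^u$ with $E^s$ uniformly contracted and $E^u$ uniformly expanded. The bundles $E^s,E^u$ are tangent to foliations $W^s,W^u$. The \emph{accessibility class} of a point consists of the points joined to it by finitely many arcs in leaves of these foliations. The map $g$ is \emph{center bunched} if
\[
\max\big(\|Dg|_{E^s}\|,\|(Dg|_{E^u})^{-1}\|\big)\cdot\|Dg|_{E^c}\|\cdot\|(Dg|_{E^c})^{-1}\|<1
\]
at every point.

We write points of $\T^4=\T^2\times\T^2$ as $(x,z)$, and regard $z$ as a complex number when it is near $0$. For $\kappa>0$ let $\Omega_\kappa=\kappa\,dx_1\wedge dx_2+dz_1\wedge dz_2$.

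\begin{thm}\label{thm main}
Let $k\ge2$. There are a hyperbolic matrix $A_*\in SL(2,\Z)$, a number $\kappa>0$ and a function $H\in C^\infty(\T^4)$ with the following properties. Let $\phi_H^t$ be the Hamiltonian flow of $H$ for $\Omega_\kappa$, and put $f=(A_*\times\id)\circ\phi^1_H$.
\begin{enumerate}
\item Near $\T^2\times\{0\}$ we have $H(x,z)=\theta(x)|z|^2+H'(x,z)$, where $H'$ is a homogeneous polynomial of degree $k+1$ in $(z,\bar z)$.
\item Every $g$ in some neighborhood of $f$ in $\Diff^k(\T^4)$ is partially hyperbolic and center bunched, and has an accessibility class of full volume.
\end{enumerate}
\end{thm}

In (2), the map $g$ need not preserve the volume or be a skew product.

\subsection{Stable ergodicity and robust transitivity}

\begin{proof}[Proof of Theorem \ref{thm A}]
Let $f$ be given by Theorem \ref{thm main}. By \cite[Theorem 0.1]{BW2}, a $C^2$, volume preserving, partially hyperbolic, center bunched diffeomorphism has the Kolmogorov property if every measurable union of accessibility classes has zero or full volume. This gives (1).

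Let $B_\rho$ be the closed disc $\{|z|\le\rho\}$. Take a smooth function $\chi$ on $\C$, equal to $1$ on $B_1$ and supported in $B_2$. For small $\rho$, replace $H$ by $H-\chi(z/\rho)H'$ in the definition of $f$. On $\T^2\times B_\rho$ the new Hamiltonian is $\theta(x)|z|^2$, whose flow preserves $|z|$. So the new map preserves $\T^2\times B_\rho$, and is neither ergodic nor transitive. The $C^j$ norm of $\chi(z/\rho)H'$ is $O(\rho^{k+1-j})$. As $\rho\to0$, the vector fields, and hence their time-one maps, therefore converge uniformly and stay bounded in $C^k$. By interpolation the new maps converge to $f$ in $C^s$ for all $s<k$. This gives (2).

Write $f(x,z)=(x',z')$. Only $H'$ contributes to the variation of $|z|$ along the flow, so for small $z$
\begin{equation}\label{eq neutral}
\big||z'|-|z|\big|\le C|z|^k .
\end{equation}
Let $Y$ be a smooth vector field on $\T^2$ equal to $-z$ near $0$, with flow $\phi_Y^t$. The maps $(\id\times\phi_Y^\epsilon)\circ f$ tend to $f$ in $C^\infty$ as $\epsilon\downarrow0$. By \eqref{eq neutral}, each of them multiplies $|z|$ by at most $e^{-\epsilon/2}$ on some neighborhood of $\T^2\times\{0\}$. It acts on this torus by $A_*$. So the torus is a hyperbolic attractor, which gives (3).
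\end{proof}

\subsection{Rates of mixing}

The same examples show that stable ergodicity implies no fixed polynomial rate of mixing.

\begin{cor}
For $f$ as in Theorem \ref{thm main} there are $c_0>0$ and $v\in C^\infty(\T^4)$ with zero mean such that
\[
\frac1n\sum_{i=0}^{n-1}\Big|\int v\cdot v\circ f^i\,d\mathrm{Leb}\Big|\ge c_0\,n^{-2/(k-1)}\qquad\text{for all }n\ge1 .
\]
\end{cor}

\begin{proof}
Fix a small $\epsilon>0$, and take $v$ with zero mean and $v=1$ on $\T^2\times B_{2\epsilon}$. By \eqref{eq neutral}, a point with $|z|\le\epsilon n^{-1/(k-1)}$ stays in this set for $n$ iterates. Hence
\[
\pi\epsilon^2n^{2-2/(k-1)}\le\Big\|\sum_{i<n}v\circ f^i\Big\|_{L^2}^2\le2n\sum_{i<n}\Big|\int v\cdot v\circ f^i\,d\mathrm{Leb}\Big| .\qedhere
\]
\end{proof}

\subsection{General approach and difficulties}

Our model is a skew product over a strongly hyperbolic automorphism of $\T^2$. All its fiber maps fix $0$. Near $0$, some are rotations and others have the form $z+c\bar z^k+\cdots$. The monomial $\bar z^k$ is the classical source of instability of a resonant elliptic point \cite{SM}. Here it prevents the fiber maps from having a common small invariant circle. The absence of common invariant circles as a mechanism of transport appears in the work of Moeckel \cite{Mo}.

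Away from $z=0$ we use standard tools: Brin's quadrilaterals \cite{Br}, holonomies prescribed at one corner, and a degree argument, as in \cite{BW1,SW,DW}. For two-dimensional centers see also \cite{RH,AV,HS}. These tools show that, for a perturbation $g$, one accessibility class contains everything outside a thin neighborhood of $\T^2\times\{0\}$. The problem is to exclude invariant tubes of arbitrarily small radius $\delta$ inside this neighborhood. There are two difficulties.

1. The radius $\delta$ may be much smaller than the distance from $g$ to the model. The term $c\bar z^k$ is then negligible compared with the lower order terms created by the perturbation, and these are arbitrary.

2. For a perturbation that is small only in $C^k$, we have no control of the $k$-jets of the holonomies. So the obstruction, which has order exactly $k$, cannot be read from them.

\subsection{Outline of the proof}

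Suppose that the complement of the large class meets a center leaf in more than one point. We first use the holonomies close to rotations. They show that, in suitable charts, the outer edge of this complement lies within $O(\delta^{k-1/5})$ of a circle of radius $\delta$, on every center leaf. This step uses only jets of order less than $k$.

We then iterate the circle by $g$ itself, whose $k$-jet is controlled, and follow the Fourier coefficient of order $k+1$ of its squared radius. Terms of lower order are invisible to this coefficient. After normalization, it is $O(\delta^{-1/5})$ by the first step, and each iterate changes it by an explicit amount. By choosing nested unstable segments in the base, we make this amount at least $1/2$ for about $\delta^{-2/5}$ consecutive iterates. This is a contradiction. Adding small kicks coherently along a chosen hyperbolic orbit is a familiar device in the study of energy growth; see for example \cite{GT}.

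\subsection{Plan of the paper}

Section \ref{sec basic} defines the model and describes the holonomies of its perturbations. Section \ref{sec main} reduces Theorem \ref{thm main} to four propositions, which are proved in Sections \ref{sec local}--\ref{sec steer}. Appendix \ref{app} contains an estimate on holonomies.

\subsection*{Notation}

We write $B_\rho=\{|z|\le\rho\}$ and $S_\rho=\{|z|=\rho\}$. A complex number is identified with the corresponding linear map of $\C$. Polynomials are polynomials in $z$ and $\bar z$. A set of angles is \emph{$\sigma$-dense} if every angle is within $\sigma$ of it. The integer $k\ge2$ is fixed, and
\[
\alpha=1/5,\qquad C^{k-\alpha}=C^{k-1,\,1-\alpha}.
\]
We use Bernstein's inequality $\|q'\|_\infty\le n\|q\|_\infty$ for trigonometric polynomials $q$ of degree at most $n$.

\section{Basic properties and standing assumptions}\label{sec basic}

\subsection{The model}

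Choose smooth functions $H_0,\dots,H_d$ on $\T^2$, with Hamiltonian vector fields $X_0,\dots,X_d$ and flows $\phi_0^t,\dots,\phi_d^t$, such that:
\begin{itemize}
\item near $0$, the function $H_0$ is a multiple of $|z|^2$, the functions $H_1,H_2$ are homogeneous polynomials of degree $k+1$, the remaining $H_m$ vanish, and
\[
X_0=iz,\qquad X_1=\bar z^k,\qquad X_2=i\bar z^k ;
\]
\item the vectors $X_0(z),\dots,X_d(z)$ span $\R^2$ at every $z\ne0$.
\end{itemize}
The three displayed fields are divergence free, so they have polynomial Hamiltonians, which we cut off. Since $X_1,X_2$ span $\R^2$ in a punctured disc about $0$, finitely many further fields supported away from $0$ give the second condition.

Let $A=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$. It has orthonormal eigenvectors $e_u,e_s$ with eigenvalues $\lambda>1$ and $\lambda^{-1}$. In the interior of the square
\[
\mathcal R=\{ae_u+be_s:0\le a,b\le1/10\}\subset\T^2
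\]
choose disjoint closed discs $D_0,\dots,D_d$. For each $m$, choose a smooth function $t_m$ supported in $D_m$ and a continuous path $p_m:[-7,7]\to D_m$ with $t_m(p_m(t))=t$. Let $\psi_x$ be the time-one map of $\sum_mt_m(x)X_m$. Then $\psi_x=\id$ on $\partial\mathcal R$, and $\psi_{p_m(t)}=\phi^t_m$. Define
\[
f_N(x,z)=(A^Nx,\psi_x(z)).
\]
With $c=t_1+it_2$, we have
\begin{equation}\label{eq jet}
\psi_x(z)=e^{it_0(x)}z+c(x)\bar z^k+O(|z|^{k+1}),\qquad t_0(x)\,c(x)=0 .
\end{equation}

The linear flow in the direction $e_u$ is minimal. So we can fix $\ell\ge1$, independent of $N$, with the following property.
\begin{itemize}
\item[$(*)$] For each $\omega\in\{\pm1,\pm i\}$, every segment of length $\ell$ parallel to $e_u$ contains a segment of length $1/\ell$ on which $c\in\omega\cdot[2,\infty)$.
\end{itemize}

\subsection{Center leaves and holonomies}

There is a constant $C$, independent of large $N$, such that the cone $\{(v,w):v\in\R e_u,\ |w|\le C|v|\}$ is invariant under $Df_N$, and the corresponding cone over $\R e_s$ is invariant under $Df_N^{-1}$. Hence $f_N$ is partially hyperbolic, and its strong leaves are graphs of slope at most $C$ over the eigenlines of $A$. After increasing $C$,
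\begin{equation}\label{eq rates}
\|Df_N|_{E^s}\|,\ \|Df_N^{-1}|_{E^u}\|\le C\lambda^{-N},\qquad\|Df_N^{\pm1}|_{E^c}\|\le C .
\end{equation}
For large $N$, the map $f_N$ is therefore center bunched and $k$-normally hyperbolic to the fibers $\{x\}\times\T^2$.

Fix such an $N$, and let $g\in\Diff^k(\T^4)$ be sufficiently $C^k$-close to $f_N$. Then $g$ is partially hyperbolic and center bunched. We use the following classical facts. The first two are the persistence theorem of Hirsch, Pugh and Shub \cite[Theorems 6.1, 6.8 and 7.1]{HPS}; see also \cite{PS}. The third is in \cite{BP}.

\begin{enumerate}
\item[(F1)] The map $g$ has a center foliation whose leaves are tori $L_x$, depending continuously on $x\in\T^2$, with $g(L_x)=L_{A^Nx}$. Each $L_x$ is the graph $\{(\gamma_x(z),z)\}$ of a $C^k$ map $\gamma_x$. As $g\to f_N$ in $C^k$, the map $\gamma_x$ tends to the constant $x$ in $C^k$, uniformly in $x$.
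\item[(F2)] For $*\in\{s,u\}$, the tori $L_{x+ae_*}$, $a\in\R$, form an immersed $C^k$ manifold tangent to $E^c\oplus E^*$ and foliated by leaves of $W^*$. Sliding along these leaves defines homeomorphisms $h^*_{x,a}:L_x\to L_{x+ae_*}$, which depend continuously on $(x,a)$.
\item[(F3)] The foliation $W^u$ is absolutely continuous. In particular, a measurable union of plaques of a foliation box has zero volume if it meets a $C^1$ transversal of the box in a null set.
\end{enumerate}

We identify each $L_x$ with $\T^2$ by the coordinate $z$. Then $g|_{L_x}$ becomes a diffeomorphism $g_x$ of $\T^2$, the holonomies become homeomorphisms of $\T^2$, and
\begin{equation}\label{eq equivariance}
g_{x+ae_u}\circ h^u_{x,a}=h^u_{A^Nx,\,\lambda^Na}\circ g_x .
\end{equation}

The next lemma is a quantitative form of the smoothness of holonomies between center leaves; compare \cite{PSW}. Its proof is in Appendix \ref{app}.

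\begin{lemma}\label{lem hol}
Let $\epsilon>0$. For every sufficiently large $N$ there is a neighborhood of $f_N$ in $\Diff^k(\T^4)$ on which, for all $x\in\T^2$ and $|a|\le\ell$,
\[
d_{C^k}(g_x,\psi_x)<\epsilon,\qquad d_{C^{k-\alpha}}(h^u_{x,a},\id)<\epsilon,\qquad d_{C^{k-\alpha}}(h^s_{x,a},\psi_{x+ae_s}^{-1}\psi_x)<\epsilon .
\]
\end{lemma}

\section{Proof of Theorem \ref{thm main}}\label{sec main}

The central statement of the paper concerns the skew products $f_N$.

\begin{thm}\label{thm model}
For every sufficiently large $N$, each $g$ in some open neighborhood of $f_N$ in $\Diff^k(\T^4)$ has an accessibility class of full volume.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm main}]
Fix such an $N$. Shrink the neighborhood so that it consists of center bunched partially hyperbolic maps. Put $A_*=A^N$ and $H(x,z)=\sum_mt_m(x)H_m(z)$. Then (1) holds. Hamilton's equations for $\Omega_\kappa$ give $\dot z=\sum_mt_m(x)X_m(z)$, while $\dot x$ is $\kappa^{-1}$ times a fixed smooth field. Thus $f\to f_N$ in $C^\infty$ as $\kappa\to\infty$, and (2) holds for large $\kappa$.
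\end{proof}

\subsection{Reduction to four propositions}

We prove Theorem \ref{thm model} by contradiction, along a sequence. Let $N_j\to\infty$, and let $g^{(j)}$ be a perturbation of $f_{N_j}$ which satisfies (F1)--(F3) and the inequalities of Lemma \ref{lem hol} with $\epsilon=1/j$.

From here to the end of Section \ref{sec steer} we drop the index $j$. Assertions are meant for all large $j$. The symbols $O(\cdot)$ and $o(\cdot)$ refer to $j\to\infty$, and are uniform in all other variables.

\begin{prop}[Localization]\label{prop local}
There is an accessibility class $\mathcal A$ of $g$ such that the closure $K$ of $\T^4\setminus\mathcal A$ is $g$-invariant and is a union of accessibility classes. Its slices $K_x=K\cap L_x$ are contained in $B_{o(1)}$.
\end{prop}

In particular, the maps $g_x$ and the holonomies send slices onto slices.

\begin{defi}
Let $\delta=\delta_j>0$ tend to $0$, and put
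\[
\eta=\delta^{k-\alpha}.
\]
A compact set $K'=K'_j\subset\C$ is \emph{$\delta$-round} if $K'\subset B_{\delta+O(\eta)}$ and every point of $S_\delta$ is within $O(\eta)$ of $K'$.
\end{defi}

Note that $\eta\le\delta^{2-\alpha}=o(\delta)$.

\begin{prop}[Roundness]\label{prop round}
Suppose that $K_0$ has at least two points for every $j$. Then there are positive numbers $\delta=o(1)$ and diffeomorphisms $P_x$ of $\T^2$, $x\in\T^2$, with $d_{C^k}(P_x,\id)=o(1)$, such that the sets $\hat K_x=P_x^{-1}(K_x)$ are $\delta$-round, uniformly in $x$.
\end{prop}

We do not need $P_x$ to depend continuously on $x$. In the situation of Proposition \ref{prop round}, write $x_n=A^{Nn}x$ and
\[
G_x=P_{x_1}^{-1}\circ g_x\circ P_x,\qquad G^n_x=G_{x_{n-1}}\circ\dots\circ G_x,\qquad n_*=\lfloor\delta^{-2\alpha}\rfloor .
\]
Then
\begin{equation}\label{eq G}
d_{C^k}(G_x,\psi_x)=o(1),\qquad G_x^n(\hat K_x)=\hat K_{x_n}.
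\end{equation}
We shall see in Lemma \ref{lem iterate} that $G_x^n(S_\delta)$ stays close to $S_\delta$ for $n\le n_*$. For these $n$, define $\vartheta_n(x)=\arg G^n_x(\delta)$ and
\begin{align*}
u_n(x)&=\frac{1}{2\pi\delta^{k+1}}\int_0^{2\pi}\big(|G^n_x(\delta e^{i\vartheta})|^2-\delta^2\big)\cos((k+1)\vartheta)\,d\vartheta,\\
\Phi_n(x)&=\Re\big(c(x_n)\,e^{-i(k+1)\vartheta_n(x)}\big).
\end{align*}
The next two propositions are stated in this situation.

\begin{prop}[The resonant harmonic]\label{prop harmonic}
For all $x\in\T^2$,
\[
u_{n_*}(x)=O(\delta^{-\alpha}),\qquad u_{n+1}(x)-u_n(x)=\Phi_n(x)+o(1)\quad(0\le n<n_*).
\]
\end{prop}

\begin{prop}[Choice of an orbit]\label{prop steer}
There is $x\in\T^2$ such that $\Phi_n(x)\ge1$ for all $0\le n<n_*$.
\end{prop}

\subsection{Proof of Theorem \ref{thm model}}

Suppose that the theorem fails. Then for infinitely many $N$ there are maps arbitrarily $C^k$-close to $f_N$ with no accessibility class of full volume. By Lemma \ref{lem hol}, we can form a sequence $g^{(j)}$ as above out of such maps. The sets $K$ then have positive volume.

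If $K_0$ had at most one point, so would every $K_x$. Each small center-stable plaque would then meet $K$ in at most one stable arc, which is a null subset of the three-dimensional plaque. Since $K$ is a union of unstable leaves, (F3) would imply that $K$ has zero volume. So $K_0$ has at least two points, and Proposition \ref{prop round} applies.

Take $x$ from Proposition \ref{prop steer}. Since $u_0(x)=0$, Proposition \ref{prop harmonic} gives
\[
\tfrac12\lfloor\delta^{-2\alpha}\rfloor\le u_{n_*}(x)=O(\delta^{-\alpha}).
\]
This is impossible, because $\delta\to0$. \qed

\section{Proof of Proposition \ref{prop local}}\label{sec local}

For $x=ae_u+be_s\in\mathcal R$, let $\Lambda_x:L_0\to L_0$ be the holonomy around the rectangle $0\to be_s\to x\to ae_u\to0$:
\[
\Lambda_x=h^u_{ae_u,-a}\circ h^s_{x,-b}\circ h^u_{be_s,a}\circ h^s_{0,b}.
\]
It depends continuously on $x$ and moves each point within its accessibility class. The map $\psi$ is the identity at the three corners other than $x$. So Lemma \ref{lem hol} gives
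\begin{equation}\label{eq loop}
\Lambda_x\text{ is bounded in }C^{k-\alpha},\qquad d_{C^{k-1}}(\Lambda_x,\psi_x)=o(1).
\end{equation}

For each $x\in\T^2$, choose a representation $x=ae_u+be_s$ with $|a|,|b|\le1$, and put $h_x=h^s_{ae_u,b}\circ h^u_{0,a}:L_0\to L_x$. In the same way,
\begin{equation}\label{eq path}
h_x\text{ is bounded in }C^{k-\alpha},\qquad d_{C^{k-1}}(h_x,\psi_x^{-1}\psi_{ae_u})=o(1).
\end{equation}

Fix $z\ne0$, and choose $m,m'$ such that $X_m(z)$ and $X_{m'}(z)$ are independent. The map $(s,t)\mapsto\phi_m^s\phi_{m'}^t(z)$ embeds a small closed disc of parameters onto a neighborhood of $z$. Take an open ball $V(z)$ about $z$ whose closure lies in the interior of this neighborhood. By \eqref{eq loop}, the continuous map
\[
(s,t)\mapsto\Lambda_{p_m(s)}\circ\Lambda_{p_{m'}(t)}(z)
\]
is uniformly $o(1)$-close to the embedding. By invariance of the degree, its image contains $V(z)$ for large $j$. Thus $V(z)\subset L_0$ lies in one accessibility class.

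For each small fixed $\rho>0$, the set $\T^2\setminus\operatorname{int}B_\rho$ is connected and is covered by finitely many of the balls $V(z)$. For large $j$ it therefore lies in a single class $\mathcal A$. These sets are nested, so $\mathcal A$ does not depend on $\rho$. Hence $L_0\setminus\mathcal A\subset B_{o(1)}$.

The maps $\psi_x^{-1}\psi_{ae_u}$ fix $0$ and are uniformly Lipschitz. By \eqref{eq path},
\[
L_x\setminus\mathcal A=h_x(L_0\setminus\mathcal A)\subset B_{o(1)} .
\]
Thus $K\subset\T^2\times B_{o(1)}$. The complement of the class $g(\mathcal A)$ also lies in $\T^2\times B_{o(1)}$. So this class meets $\mathcal A$, and $g(\mathcal A)=\mathcal A$. It follows that $g(K)=K$.

Finally, the closure of a union of leaves of a foliation is a union of leaves. Applying this to $W^s$ and $W^u$, we see that $K$ is a union of accessibility classes. \qed

\section{Proof of Proposition \ref{prop round}}\label{sec round}

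We shall use the following observation twice.

\begin{lemma}\label{lem center}
Let $\Gamma:B_{2\delta}\to\C$ satisfy $D\Gamma=\omega+o(1)$, where $|\omega|=1$. Suppose that $\Gamma(Z)\subset B_{\delta+o(\delta)}$, where $Z$ is a set of points of modulus $\delta+o(\delta)$ whose arguments are $1$-dense. Then $\Gamma(z)=\omega z+o(\delta)$ on $B_{2\delta}$.
\end{lemma}

\begin{proof}
With $v=\Gamma(0)$ we have $\Gamma(z)=v+\omega z+o(\delta)$. If $v\ne0$, choose $z\in Z$ such that the angle between $\omega z$ and $v$ is at most $1$. Then $|v+\omega z|\ge|z|+|v|\cos1$. Hence $|v|=o(\delta)$.
\end{proof}

\subsection{Step I: A normal form for one loop}

By \eqref{eq loop}, on a fixed disc about $0$ the map $\Lambda_{p_0(t)}$ is $o(1)$-close in $C^{k-1}$ to the rotation $z\mapsto e^{it}z$. We put $\Lambda_{p_0(1)}$ in Poincar\'e--Dulac normal form up to degree $k-1$.

This map has a fixed point at distance $o(1)$ from $0$, which we translate to $0$. A real linear change of variable, $o(1)$-close to the identity, turns the derivative there into a complex number $\mu_0=e^i+o(1)$. Next we remove, degree by degree, the monomials $z^a\bar z^b$ with $2\le a+b\le k-1$ and $a-b\ne1$. Their coefficients are $o(1)$. The divisors $\mu_0^a\bar\mu_0^b-\mu_0$ tend to $e^{i(a-b)}-e^i\ne0$. So each change of variable has coefficients $o(1)$-close to those of the identity.

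Cutting off the resulting polynomial map outside a fixed disc, we obtain a diffeomorphism $P$ of $\T^2$ which tends to the identity in $C^\infty$. Put
\[
\Gamma_t=P^{-1}\circ\Lambda_{p_0(t)}\circ P\quad(0\le t\le7),\qquad\hat K=P^{-1}(K_0).
\]
The maps $\Gamma_t$ preserve $\hat K$ and are bounded in $C^{k-\alpha}$. Near $0$ they satisfy $D\Gamma_t=e^{it}+o(1)$. Moreover
\begin{equation}\label{eq normal}
\Gamma_1(z)=z\,\mu(|z|^2)+O(|z|^{k-\alpha}),
\end{equation}
where $\mu$ is a polynomial of bounded degree whose coefficients are $o(1)$-close to those of the constant $e^i$.

Let $z_*$ be a point of $\hat K$ of maximal modulus, and put $\delta=|z_*|$. Then $\delta>0$, since $\hat K$ has at least two points. Also $\delta=o(1)$, by Proposition \ref{prop local}.

\subsection{Step II: Finitely many points near the circle}

Let $R(r)=r|\mu(r^2)|$. Then $R'=1+o(1)$ on $[0,2\delta]$. By \eqref{eq normal}, $|\Gamma_1(z)|=R(|z|)+O(\eta)$ on $B_{2\delta}$.

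Since $\Gamma_1(z_*)\in\hat K\subset B_\delta$, we have $R(\delta)\le\delta+O(\eta)$. Since $\Gamma_1^{-1}(z_*)\in B_\delta$ and $R$ is increasing, we have $\delta\le R(\delta)+O(\eta)$. Hence $R(\delta)=\delta+O(\eta)$. By induction, for each fixed $n$,
\[
|\Gamma_1^n(z_*)|=\delta+O(\eta),\qquad\arg\Gamma_1^n(z_*)=\arg z_*+n+o(1).
\]
Put $\sigma=1/(10k)$. The positive integers are dense modulo $2\pi$. So a fixed number of these iterates form a set $Z\subset\hat K$ of points of modulus $\delta+O(\eta)$ whose arguments are $\sigma$-dense.

\subsection{Step III: The whole circle}

\begin{lemma}\label{lem circle}
We have $|\Gamma_t|=\delta+O(\eta)$ on $S_\delta$, for all $0\le t\le7$.
\end{lemma}

\begin{proof}
Since $\Gamma_t(Z)\subset B_\delta$, Lemma \ref{lem center} gives
\begin{equation}\label{eq near rotation}
\Gamma_t(z)=e^{it}z+o(\delta)\quad\text{on }B_{2\delta}.
\end{equation}
Let
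\[
q(\vartheta)=\delta^{-1}\big(|\Gamma_t(\delta e^{i\vartheta})|^2-\delta^2\big).
\]
On $B_{2\delta}$, the map $\Gamma_t$ is within $O(\eta)$ of its Taylor polynomial of degree $k-1$ at $0$. So $q$ is within $O(\eta)$ of a trigonometric polynomial of degree at most $2k$. By Bernstein's inequality,
\begin{equation}\label{eq bernstein}
|q(\vartheta)-q(\vartheta')|\le2k\|q\|_\infty|\vartheta-\vartheta'|+O(\eta).
\end{equation}

For $z\in Z$ we have $|\Gamma_t(z)|\le\delta$ and $|z|=\delta+O(\eta)$. Hence $q(\arg z)\le O(\eta)$.

For a lower bound, let $z\in Z$ and $w=\Gamma_t^{-1}(z)$. Then $w\in\hat K$, so $|w|\le\delta$, and $w=e^{-it}z+o(\delta)$ by \eqref{eq near rotation}. On the annulus $B_\delta\setminus B_{\delta/2}$, the radial derivative of $|\Gamma_t|$ is $1+o(1)>0$. Therefore
\[
|\Gamma_t(\delta w/|w|)|\ge|\Gamma_t(w)|=|z|\ge\delta-O(\eta),
\]
that is, $q(\arg w)\ge-O(\eta)$. The arguments of these points $w$ are $2\sigma$-dense.

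Combining both bounds with \eqref{eq bernstein}, we get $\|q\|_\infty\le4k\sigma\|q\|_\infty+O(\eta)$. Since $4k\sigma=2/5$, it follows that $\|q\|_\infty=O(\eta)$.
\end{proof}

The path $t\mapsto\Gamma_t(z_*)$, $0\le t\le7$, is continuous and lies in $\hat K$. By \eqref{eq near rotation} and $7>2\pi$, it meets every ray from $0$. By Lemma \ref{lem circle}, it stays within $O(\eta)$ of $S_\delta$. Hence $\hat K$ is $\delta$-round.

\subsection{Step IV: The other center leaves}

Let $h_x$ be as in \eqref{eq path}. By \eqref{eq jet}, the $(k-1)$-jet of $\psi_x^{-1}\psi_{ae_u}$ at $0$ is a rotation $z\mapsto\omega_xz$. Consider the Taylor polynomial of degree $k-1$ at $0$ of the map
\[
z\mapsto h_x\big(P(\omega_x^{-1}z)\big).
\]
By \eqref{eq path}, its coefficients are $o(1)$-close to those of the identity. So it agrees, on a fixed disc about $0$, with a diffeomorphism $P_x$ of $\T^2$ such that $d_{C^k}(P_x,\id)=o(1)$. The $C^{k-\alpha}$ bound in \eqref{eq path} gives
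\[
h_x\big(P(\omega_x^{-1}z)\big)=P_x(z)+O(\eta)\quad\text{on }B_\delta .
\]
Since $K_x=h_x(P(\hat K))$, the set $P_x^{-1}(K_x)$ is within Hausdorff distance $O(\eta)$ of $\omega_x\hat K$. It is therefore $\delta$-round, uniformly in $x$. \qed

\section{Proof of Proposition \ref{prop harmonic}}\label{sec harmonic}

\subsection{Iterates of the circle}

The next lemma shows that radial errors do not accumulate under iteration.

\begin{lemma}\label{lem confine}
Let $K',K''$ be $\delta$-round, and let $\Gamma$ be a homeomorphism of $\T^2$ with $\Gamma(K')=K''$. If $\Gamma$ and $\Gamma^{-1}$ are $2$-Lipschitz on $B_{3\delta/2}$, then $|\Gamma|=\delta+O(\eta)$ on $S_\delta$.
\end{lemma}

\begin{proof}
Each point of $S_\delta$ is within $O(\eta)$ of both $K'$ and $K''$. So $\Gamma(S_\delta)$ and $\Gamma^{-1}(S_\delta)$ lie in $B_{\delta+C\eta}$, for some constant $C>0$. This proves the upper bound.

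The map $\Gamma^{-1}$ is open and sends $B_\delta$ into $B_{O(\delta)}$. Hence its modulus on $B_\delta$ is maximal on the boundary, and $\Gamma^{-1}(B_\delta)\subset B_{\delta+C\eta}$. Thus $|\Gamma|>\delta$ on $S_{\delta+2C\eta}$. The Lipschitz bound now gives $|\Gamma|\ge\delta-4C\eta$ on $S_\delta$.
\end{proof}

\begin{lemma}\label{lem iterate}
For each $x$ there is a complex number $\nu_x$ of modulus one such that
\begin{equation}\label{eq one step}
G_x(z)=\nu_xz+O(\delta^{2-\alpha}),\qquad DG_x(z)=\nu_x+O(\delta^{1-\alpha})\qquad\text{on }B_{3\delta}.
\end{equation}
For $n\le n_*$, the map $G^n_x$ is $2$-Lipschitz on $B_{3\delta/2}$, and
\begin{equation}\label{eq n steps}
|G^n_x(\delta e^{i\vartheta})|=\delta+O(\eta),\qquad\arg G^n_x(\delta e^{i\vartheta})=\vartheta+\vartheta_n(x)+O(\delta^{1-3\alpha}).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq jet} and \eqref{eq G}, the derivatives of $G_x$ and $G_x^{-1}$ on $B_{3\delta}$ are $o(1)$-close to rotations. So Lemma \ref{lem confine} applies to $G_x$.

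Write the affine part of $G_x$ at $0$ as $v+az+b\bar z$. Then $|a|=1+o(1)$ and $b=o(1)$. The affine part differs from $G_x$ by $O(\delta^2)$ on $B_{3\delta}$. Since $\eta\le\delta^{2-\alpha}$, we get
\[
|v+a\delta e^{i\vartheta}+b\delta e^{-i\vartheta}|^2=\delta^2+O(\delta^{3-\alpha}).
\]
The Fourier coefficients of the left side of orders $2$, $1$ and $0$ are
\[
a\bar b\,\delta^2,\qquad(a\bar v+v\bar b)\,\delta,\qquad|v|^2+(|a|^2+|b|^2)\delta^2 .
\]
They give, in turn, $b=O(\delta^{1-\alpha})$, $v=O(\delta^{2-\alpha})$ and $|a|=1+O(\delta^{1-\alpha})$. This proves \eqref{eq one step}, with $\nu_x=a/|a|$. It follows that $G_x(B_{3\delta})\supset B_{2\delta}$, and that $G_x^{-1}$ satisfies the same estimates on $B_{2\delta}$, with $\bar\nu_x$ in place of $\nu_x$.

Now let $n\le n_*$, so that $n\delta^{1-\alpha}\le\delta^{1-3\alpha}=o(1)$. Points of $B_{3\delta/2}$ remain in $B_{2\delta}$ under $n$ forward or backward steps. By the chain rule, $G^n_x$ and its inverse are $2$-Lipschitz on $B_{3\delta/2}$. Lemma \ref{lem confine}, applied to $G_x^n$, gives the first part of \eqref{eq n steps}. By \eqref{eq one step}, the map $G^n_x$ is within $O(\delta^{2-3\alpha})$ of a rotation on $S_\delta$. This gives the second part.
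\end{proof}

By \eqref{eq n steps},
\[
u_{n_*}(x)=O(\delta^{-k-1}\cdot\delta\eta)=O(\delta^{-\alpha}),
\]
which is the first assertion of Proposition \ref{prop harmonic}.

\subsection{The increment}

Fix $x$ and $n<n_*$, and put $Q(z)=|G_{x_n}(z)|^2-|z|^2$. Then
\begin{equation}\label{eq increment}
u_{n+1}(x)-u_n(x)=\frac1{2\pi\delta^{k+1}}\int_0^{2\pi}Q\big(G^n_x(\delta e^{i\vartheta})\big)\cos((k+1)\vartheta)\,d\vartheta .
\end{equation}
By Lemma \ref{lem iterate},
\begin{equation}\label{eq Q}
\nabla Q=O(\delta^{2-\alpha})\ \text{ on }B_{2\delta},\qquad Q=O(\delta\eta)\ \text{ on }S_\delta .
\end{equation}

Let $T$ be the Taylor polynomial of degree $k$ of $G_{x_n}$ at $0$. By \eqref{eq G} and the smoothness of $\psi$, the oscillation of $D^kG_{x_n}$ on $B_{2\delta}$ is $o(1)$. So $G_{x_n}=T+o(\delta^k)$ there. Since $G_{x_n}=O(\delta)$, we obtain
\[
Q=\tilde Q+o(\delta^{k+1})\ \text{ on }B_{2\delta},\qquad\text{where}\quad\tilde Q(z)=|T(z)|^2-|z|^2=\sum_{a+b\le2k}q_{ab}z^a\bar z^b .
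\]
By \eqref{eq jet} and \eqref{eq G}, the coefficients of $T$ are $o(1)$-close to those of $e^{it_0(x_n)}z+c(x_n)\bar z^k$. Recall that $t_0c=0$. Hence the $q_{ab}$ are bounded, and
\begin{equation}\label{eq coefficient}
q_{0,k+1}=\overline{q_{k+1,0}}=c(x_n)+o(1).
\end{equation}

We now replace the point $G^n_x(\delta e^{i\vartheta})$ in \eqref{eq increment} by $\delta e^{i(\vartheta+\vartheta_n(x))}$, in two steps.

First we project it radially to $S_\delta$. By \eqref{eq n steps} and \eqref{eq Q}, this changes $Q$ by $O(\delta^{2-\alpha}\eta)=O(\delta^{k+2-2\alpha})$.

Then we move it along $S_\delta$, through an angle $O(\delta^{1-3\alpha})$. On $S_\delta$, the function $\tilde Q$ is a trigonometric polynomial of degree at most $2k$, and its size is $O(\delta\eta)$ by \eqref{eq Q}. By Bernstein's inequality, this second step changes $\tilde Q$ by $O(\delta\eta\cdot\delta^{1-3\alpha})=O(\delta^{k+2-4\alpha})$.

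Since $4\alpha<1$, both errors are $o(\delta^{k+1})$. Thus
\[
Q\big(G^n_x(\delta e^{i\vartheta})\big)=\tilde Q\big(\delta e^{i(\vartheta+\vartheta_n(x))}\big)+o(\delta^{k+1}).
\]
Insert this in \eqref{eq increment}. Only the monomials with $|a-b|=k+1$ contribute to the integral. These are $z^{k+1}$, $\bar z^{k+1}$, and monomials of degree at least $k+3$. By \eqref{eq coefficient},
\[
u_{n+1}(x)-u_n(x)=\Re\big(q_{0,k+1}e^{-i(k+1)\vartheta_n(x)}\big)+O(\delta^2)+o(1)=\Phi_n(x)+o(1).
\]
This completes the proof. \qed

\section{Proof of Proposition \ref{prop steer}}\label{sec steer}

\begin{lemma}\label{lem angle}
If $n\le n_*$ and $|a|\le\ell\lambda^{-Nn}$, then $\vartheta_n(x+ae_u)=\vartheta_n(x)+o(1)$ modulo $2\pi$.
\end{lemma}

\begin{proof}
For $y\in\T^2$ and $|b|\le\ell$, let $\hat h_{y,b}=P_{y+be_u}^{-1}\circ h^u_{y,b}\circ P_y$. By Lemma \ref{lem hol}, $D\hat h_{y,b}=1+o(1)$. This map sends the $\delta$-round set $\hat K_y$ onto the $\delta$-round set $\hat K_{y+be_u}$. By Lemma \ref{lem center},
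\[
\hat h_{y,b}(z)=z+o(\delta)\quad\text{on }B_{2\delta}.
\]
By \eqref{eq equivariance},
\[
G^n_{x+ae_u}\circ\hat h_{x,a}=\hat h_{x_n,\,\lambda^{Nn}a}\circ G^n_x .
\]
Evaluate this identity at $z=\delta$. Since $G^n_{x+ae_u}$ is $2$-Lipschitz on $B_{3\delta/2}$, we obtain $G^n_{x+ae_u}(\delta)=G^n_x(\delta)+o(\delta)$. Both points have modulus $\delta+o(\delta)$, and the lemma follows.
\end{proof}

We construct closed segments $J_0\supset J_1\supset\dots\supset J_{n_*}$ in $\T^2$, parallel to $e_u$, such that $J_n$ has length $\ell\lambda^{-Nn}$ and $\Phi_n\ge1$ on $J_{n+1}$. Take any $J_0$ of length $\ell$.

Suppose that $J_n$ has been chosen, with $n<n_*$. Fix $y\in J_n$, and choose $\omega\in\{\pm1,\pm i\}$ such that
\[
\Re\big(\omega e^{-i(k+1)\vartheta_n(y)}\big)\ge1/\sqrt2 .
\]
The segment $A^{Nn}J_n$ has length $\ell$. By $(*)$, it contains a segment of length $1/\ell$ on which $c\in\omega\cdot[2,\infty)$. Since $\lambda^N\ge\ell^2$ for large $j$, the preimage of that segment contains a segment $J_{n+1}\subset J_n$ of length $\ell\lambda^{-N(n+1)}$. By Lemma \ref{lem angle} and the boundedness of $c$,
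\[
\Phi_n(x)\ge\sqrt2-o(1)\ge1\qquad\text{for }x\in J_{n+1}.
\]
Any point $x\in J_{n_*}$ has the required property. \qed

\appendix

\section{Holonomies between center leaves}\label{app}

\begin{proof}[Proof of Lemma \ref{lem hol}]
In this proof, $C$ denotes constants independent of $N$, $n$ and $g$. The neighborhood of $f_N$ is chosen after $N$.

The point $g_x(z)$ is the second coordinate of $g(\gamma_x(z),z)$. By (F1), $g_x\to\psi_x$ in $C^k$, uniformly in $x$, as $g\to f_N$. This proves the first inequality. In particular, we may assume that the derivatives of $g_x^{\pm1}$ of order at most $k$ are bounded by $C$.

The strong bundles and the local strong leaves depend continuously on the diffeomorphism. Recall that the strong leaves of $f_N$ have slope at most $C$. So we may also assume that $g$ satisfies \eqref{eq rates}, and that the strong arcs defining $h^s_{x,a}$ and $h^u_{x,a}$, for $|a|\le\ell$, have length at most $C$.

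Let $y=x+ae_s$ and $h=h^s_{x,a}$. Write $g^n_x$ for the restriction of $g^n$ to $L_x$, in the coordinate $z$, and put
\[
h_n=(g^n_y)^{-1}\circ g^n_x\qquad(n\ge1).
\]
By the contraction of stable arcs, the distance between $g^n_y(h(z))$ and $g^n_x(z)$ is at most $C^n\lambda^{-Nn}$. Applying $(g^n_y)^{-1}$, we get
\[
d_{C^0}(h_n,h)\le C^n\lambda^{-Nn}.
\]
By the chain rule, the derivatives of $h_n$ of order at most $k$ are bounded by $C^n$.

For large $N$, the difference $v_n=h_{n+1}-h_n$ is uniformly small, so we can regard it as a map $\T^2\to\R^2$. By the interpolation inequality for H\"older norms,
\[
\|v_n\|_{C^{k-\alpha}}\le C\|v_n\|_{C^0}^{\alpha/k}\|v_n\|_{C^k}^{1-\alpha/k}\le C^n\lambda^{-\alpha Nn/k}.
\]
Summing over $n\ge1$, we see that $h$ is of class $C^{k-\alpha}$, and that $d_{C^{k-\alpha}}(h,h_1)<\epsilon/2$ if $N$ is large. As $g\to f_N$, the map $h_1=g_y^{-1}g_x$ tends to $\psi_y^{-1}\psi_x$ in $C^k$, uniformly in $x$ and $y$. This proves the inequality for $h^s_{x,a}$.

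For $y=x+ae_u$, apply the same argument to $g^{-1}$. It shows that $h^u_{x,a}$ is within $\epsilon/2$ in $C^{k-\alpha}$ of $g_{y'}\circ g_{x'}^{-1}$, where $x'=A^{-N}x$ and $y'=A^{-N}y$. The distance between $x'$ and $y'$ is at most $\ell\lambda^{-N}$. So $g_{y'}\circ g_{x'}^{-1}$ is as close to the identity in $C^k$ as we wish, provided that $N$ is large and $g$ is close to $f_N$. This proves the inequality for $h^u_{x,a}$.
\end{proof}

\end{document}
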